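\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\wP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dom}{\mathcal O}
\newcommand{\bdom}{\overline{\mathcal O}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathscr D}
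\newcommand{\Tay}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Singular Stochastic Heat Equations\\ on Polygonal and Rough Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for singular semilinear stochastic heat equations on bounded open sets $\dom\subset\R^d$ whose boundary may have corners or be fractal. The only geometric hypothesis is a power bound for the survival probability of Brownian motion near $\partial\dom$. It holds on all Lipschitz domains and on all simply connected planar domains. For systems of generalised KPZ type in the full subcritical regime, the solutions of the renormalised equations converge, up to a blow-up time, in H\"older norm up to the boundary. The counterterms are those of the whole-space problem. For the dynamical $\Phi^4_3$ model we obtain global solutions and a bound that does not depend on the initial condition. On non-convex polygons we isolate the corner singularity and show that its coefficient is H\"older continuous in time. The proofs rest on a Schauder estimate for modelled distributions that needs no bound on derivatives of the Dirichlet heat kernel up to the boundary.
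\end{abstract}

\section{Introduction}

Let $\dom\subset\R^d$ be a bounded open set. We study stochastic heat equations on $\dom$ with zero Dirichlet boundary condition when both the noise and the boundary are rough. Our first object is the system
\begin{equation}\label{eqA}
\partial_tu=\Delta u+F(u,\nabla u)+\sum_{l=1}^mG_l(u)\xi_l,\qquad u|_{\partial\dom}=0,\quad u(0)=u_0.
\end{equation}
Here $u$ is $\R^n$-valued, the $G_l$ are smooth, and $F$ is a polynomial of degree at most two in $\nabla u$ whose coefficients are smooth functions of $u$. The noises $\xi_l$ have parabolic H\"older regularity $\alpha-2$ for some $\alpha\in(0,1)$. This class contains the generalised parabolic Anderson model and the generalised KPZ equation, and it is subcritical for every $\alpha>0$. Our second object is the dynamical $\Phi^4_3$ model
\begin{equation}\label{eqB}
\partial_tu=\Delta u-u^3+\xi,\qquad u|_{\partial\dom}=0,\quad u(0)=u_0,
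\end{equation}
where $d=3$ and $\xi$ is space-time white noise. Both equations contain products that are classically undefined and have to be renormalised.

The interplay between an irregular noise and an irregular boundary has mostly been studied within It\^o's theory. Lindner \cite{Lin14} considered the semilinear heat equation with trace class noise on a polygon. Following Grisvard \cite{Gri92}, he split the solution into a regular part and a part carrying the corner singularity, both of negative Sobolev regularity in time. Weights built from the distance to the boundary were introduced for SPDEs by Krylov \cite{Kry94}. They were used on non-smooth domains by Kim \cite{Kim14} and on polygons by Cioica-Licht, Kim and Lee \cite{CKL19}; see \cite{LLRV25,Seo23} for recent developments of the underlying linear theory. These results do not reach equations that need renormalisation.

Singular equations, on the other hand, have a general theory on the torus, due to Hairer \cite{Hai14} and to \cite{BCCH21,BHZ19,CH16,HS24}. Boundaries were brought into this theory by Gerencs\'er and Hairer. They treated the KPZ equation on an interval and the generalised parabolic Anderson model on a square in \cite{GH19}, and the Anderson model and, locally in time, the $\Phi^4_3$ model on a cube in \cite{GH22}. They expected the shape of the domain to be inessential, but their arguments use flat faces and the explicit form of the Green's function. The linear Anderson Hamiltonian has been constructed on cubes \cite{Lab19} and on general bounded domains \cite{MvZ22}. Methods based on heat semigroups cover certain equations in other geometries, for instance with position-dependent counterterms \cite{BB19} or in the regime of Wick renormalisation \cite{CY26}. We are not aware of a solution theory for the class \eqref{eqA}, or for \eqref{eqB}, even on a ball.

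We give such a theory under a single hypothesis on $\dom$. If $\tau$ is the exit time of Brownian motion from $\dom$ and $\rho$ is the distance to the boundary, we assume that for some $a>0$
\[
\wP_x(\tau>t)\le C\big(\rho(x)/\sqrt t\,\big)^a .
\]
This covers Lipschitz domains, polyhedra and the Koch snowflake. Theorem~\ref{thmA} states that the renormalised approximations of \eqref{eqA} converge in $C^\eta$ up to the boundary for every $\eta<\min\{a,\alpha\}$. No boundary renormalisation and no new stochastic estimate is needed. Theorem~\ref{thmB} states that \eqref{eqB} is globally well posed on all these domains and comes down from infinity, which extends the theorem of Mourrat and Weber \cite{MW17} for the torus. Theorem~\ref{thmC} returns to the question of \cite{Lin14}. At a non-convex corner of a polygon with angle $\pi/\mu$, and for $\alpha>\mu$, the solution of \eqref{eqA} satisfies
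\[
u(t,x)=\Phi(t)\,r^{\mu}\sin(\mu\theta)+O(r^\alpha),\qquad x=(r\cos\theta,r\sin\theta),
\]
with a H\"older continuous function $\Phi$.

The main obstacle is that the Dirichlet heat kernel of a rough domain has no regularity at the boundary beyond a small H\"older exponent, whereas the local expansions of the solution have order larger than one. We therefore do not lift this kernel to the regularity structure. We first solve the linear problem in $C^\eta$, for right-hand sides that are only tested away from the boundary. On each Whitney ball this solution differs from a whole-space convolution by a smooth function, and Hairer's Schauder theorem gives the top-order estimate with the correct scaling. The remaining Taylor coefficients are then recovered from the $C^\eta$ bound. The outcome is Theorem~\ref{thmS}.

Several ingredients are borrowed. The weighted spaces are variants of those in \cite[Section~6]{Hai14} and \cite{GH19}. Combining a zeroth-order boundary estimate with interior regularity is the strategy of \cite{Kim14,Kry94,Seo23}, and Lemma~\ref{lemOcc} is a parabolic counterpart of Ancona's barrier \cite{Anc86}. For \eqref{eqB} we subtract the linear solution as in \cite{DPD03}. Global bounds are deduced from the local theory at the time scale $\|u\|_\infty^{-2}$, an idea developed by Chevyrev and Gubinelli \cite{CG25}; see also \cite{MW20}.

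Section~\ref{secSet} contains the assumptions and the results we quote. The main theorems are stated in Section~\ref{secMain}. The linear theory is developed in Section~\ref{secAux}, and the theorems are proved in Section~\ref{secProof}. Examples of admissible domains are collected in Appendix~\ref{app}.

\medskip
\noindent\textbf{Notation and Conventions.}
For $z=(t,x)\in\R^{1+d}$ we put $\|z\|=\max\{|t|^{1/2},|x|\}$. Balls $B(z,r)$, H\"older norms $\|\cdot\|_{C^\eta}$ and seminorms $[\,\cdot\,]_\eta$ refer to this distance, and in the length $|k|$ of a multi-index the time variable counts twice. We write $L=\partial_t-\Delta$ and call $w$ caloric if $Lw=0$. The heat kernel of $\R^d$, extended by zero to $t\le0$, is denoted by $P$. A test function $\varphi$ is smooth, supported in $B(0,1)$, and has $C^N$-norm at most one for a fixed large $N$. We set $\varphi_z^\lambda(t',x')=\lambda^{-d-2}\varphi(\lambda^{-2}(t'-t),\lambda^{-1}(x'-x))$. Further, $\rho(x)=\operatorname{dist}(x,\R^d\setminus\dom)$, and $C^\eta_0(\dom)$ is the space of functions in $C^\eta(\bdom)$ that vanish on $\partial\dom$. Systems are treated componentwise. Constants implied by $\lesssim$ may depend on $\dom$, on the exponents, on the nonlinearities and on a bound for the model, but not on the length of the time interval if this is at most one.

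\section{Setting and assumptions}\label{secSet}

\subsection{The domain}

Let $W$ be a Brownian motion with generator $\Delta$, started at $x$ under $\wP_x$, and let $\tau$ be its first exit time from $\dom$. This process is unrelated to the noise.

\begin{assumption}\label{assO}
The set $\dom\subset\R^d$ is bounded and open, and there are $a\in(0,1]$ and $C>0$ such that
\[
\wP_x(\tau>t)\le C\big(\rho(x)/\sqrt t\,\big)^a,\qquad x\in\dom,\ t>0.
\]
\end{assumption}

This holds for some $a>0$ on every Lipschitz domain, for every $a<1/2$ on simply connected planar domains, and for every $a<\pi/\vartheta$ on polygons with largest interior angle $\vartheta>\pi$; see Appendix~\ref{app}. It is in force throughout the paper.

\subsection{Equations and models}\label{secModels}

We refer to \eqref{eqA} as case (A) and to \eqref{eqB} as case (B). In case (A) the noise symbols $\Xi_l$ have homogeneity $\alpha-2$. In case (B) the noise symbol $\Xi$ has homogeneity $-2-\nu$, where $\nu\in(1/2,2/3)$ is close to $1/2$, and we put $\alpha=2-3\nu$. Lowering $\alpha$ slightly if necessary, we take it irrational. We fix a small $\gamma\in(0,\alpha)$.

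Let $\cT=\bigoplus_\beta\cT_\beta$ be the regularity structure associated with the equation in \cite{BHZ19,Hai14}, with polynomial sector $\bar\cT$, abstract derivatives $\sD_i$ and abstract integration $\cI$, which vanishes on $\bar\cT$. The norm of the component in $\cT_\beta$ is written $|\cdot|_\beta$, and $\cQ_{<\gamma}$ is the projection onto homogeneities below $\gamma$. Let $\cV$ be the sector spanned by the symbols that describe the right-hand side of the equation, omitting $\Xi$ in case (B). It is stable under multiplication by polynomials, and its lowest homogeneity is $\alpha-2$. The sector $\cU=\bar\cT\oplus\cI\cV$ is function-like, and its lowest positive homogeneity is $\alpha$.

We fix a compactly supported kernel $K$ that is smooth away from the origin, equals $P$ near the origin, vanishes for $t<0$ and annihilates polynomials of degree at most three. All models $Z=(\Pi,\Gamma)$ are admissible models on $\R^{1+d}$ for this kernel. In particular, locally uniformly and for $\sigma\in\cT_\beta$ of norm one,
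\[
|(\Pi_z\sigma)(\varphi_z^\lambda)|\lesssim\lambda^\beta,\qquad |\Gamma_{zz'}\sigma|_{\beta'}\lesssim\|z-z'\|^{\beta-\beta'}\quad(\beta'\le\beta).
\]
The space $\cD^\gamma$ consists of functions $f$ with values in $\cT_{<\gamma}$ for which $|f(z)|_\beta$ and $|f(z')-\Gamma_{z'z}f(z)|_\beta/\|z-z'\|^{\gamma-\beta}$ are locally bounded. The Taylor lift of a smooth function $g$ is $\Tay g=\sum_{|k|<\gamma+2}\partial^kg\,X^k/k!$.

We use the following results of \cite{Hai14}.

\begin{itemize}
\item[(R1)] \emph{Reconstruction} (Theorem~3.10, Lemma~6.7, Proposition~3.28, Remark~3.15). If $f\in\cD^{\gamma_1}$ on an open set and $\gamma_1>0$, there is a unique distribution $\cR f$ on that set with
\[
|(\cR f-\Pi_zf(z))(\varphi_z^\lambda)|\lesssim\lambda^{\gamma_1}\|f\|_{\cD^{\gamma_1}(B(z,2\lambda))}.
\]
If $f$ takes values in a function-like sector, then $\cR f$ is the coefficient of $\one$. For smooth models, $\cR f(z)=(\Pi_zf(z))(z)$.

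\item[(R2)] \emph{Products and composition} (Theorems~4.7 and 4.16). Let $f_i\in\cD^{\gamma_i}$ take values in sectors of regularity $\alpha_i\le0$ on which the product is defined. Then the truncated product belongs to $\cD^{\min\{\gamma_1+\alpha_2,\gamma_2+\alpha_1\}}$, with a bilinear bound. In case (A), the composition $U\mapsto\hat G(U)$ with a smooth function $G$ is bounded and Lipschitz on bounded sets of $\cU$-valued elements of $\cD^{\gamma+2}$. These estimates are local and use only the bounds on $\Gamma$ and its multiplicativity.

\item[(R3)] \emph{Schauder estimate} (Theorem~5.12). For $\cV$-valued $f\in\cD^\gamma$ on $\R^{1+d}$ there is $\cK f\in\cD^{\gamma+2}$ such that $\cK f-\cI f$ is $\bar\cT$-valued and $\cR\cK f=K*\cR f$. The norm of $\cK f$ on a compact set is bounded by a constant times the norm of $f$ on a fixed neighbourhood of that set.
\end{itemize}

Let $\varrho$ be a smooth compactly supported function on $\R^{1+d}$ with integral one, let $\xi_\eps=\varrho_0^\eps*\xi$, and let $Z_\eps$ be the BPHZ model of $\xi_\eps$ \cite{BHZ19}. Our hypothesis on the noise does not involve $\dom$.

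\begin{assumption}\label{assN}
As $\eps\to0$, the models $Z_\eps$ converge in probability, on every compact set, to a model $Z$ that does not depend on $\varrho$.
\end{assumption}

In case (B) this is a theorem \cite[Section~10.5]{Hai14}. In case (A) it holds for spatial white noise on $\R^2$ and every $\alpha<1$ \cite[Section~10.4]{Hai14}. It also holds for $d\ge2$, every $\alpha\in(0,1)$, and stationary centred Gaussian noises whose covariance $\mathsf C$ satisfies $|\partial^k\mathsf C(z)|\lesssim\|z\|^{2\alpha'-4-|k|}$ near the origin for some $\alpha'>\alpha$ and is smooth elsewhere \cite{CH16}; see also \cite{HS24}. Only a bounded neighbourhood of $\dom$ matters, so the noise may be taken periodic with a large period.

The renormalised equations are
\begin{align}
Lu_\eps&=F(u_\eps,\nabla u_\eps)+\sum_lG_l(u_\eps)\xi_{l,\eps}-\Upsilon_\eps(u_\eps,\nabla u_\eps)&&\text{in case (A)},\label{renA}\\
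Lu_\eps&=-u_\eps^3+C_\eps u_\eps+\xi_\eps&&\text{in case (B)},\label{renB}
\end{align}
with $u_\eps=0$ on $\partial\dom$ and $u_\eps(0)=u_0$. Here $\Upsilon_\eps$ and $C_\eps$ are the BPHZ counterterms of the problem without boundary. The function $\Upsilon_\eps$ is smooth, and it is affine in $\nabla u_\eps$ by power counting.

For $\cU$-valued $U$ we define the lifted nonlinearity by
\[
\cN(U)=\cQ_{<\gamma}\Big(\hat F(U,\sD U)+\sum_l\hat G_l(U)\Xi_l\Big)\quad\text{(A)},\qquad
\cN(U)=-\cQ_{<\gamma}(Y+U)^3\quad\text{(B)}.
\]
In case (B), $Y=\cI\Xi-\Tay h$ for a smooth function $h$ that will be chosen in Subsection~\ref{secGauss}. The last result we quote identifies the renormalised equations; see \cite[Sections~3 and 5]{BCCH21} and \cite[Proposition~9.10]{Hai14}. It is a pointwise algebraic identity for $(\Pi_z\cN(U)(z))(z)$, so no boundary condition enters its proof.

\begin{itemize}
\item[(R4)] Let $U\in\cD^{\gamma+2}$ on an open set, with respect to $Z_\eps$, and suppose that $U-\cI\cN(U)$ is $\bar\cT$-valued. In case (A), $\cR\cN(U)$ is the right-hand side of \eqref{renA} with $u_\eps=\cR U$. In case (B), $\cR\cN(U)=-u_\eps^3+C_\eps u_\eps$ with $u_\eps=K*\xi_\eps-h+\cR U$.
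\end{itemize}

\subsection{Weighted spaces of modelled distributions}

A cylinder is a set $D=(t_0,t_0+T)\times\dom$. For $z=(t,x)\in D$ put
\[
\delta(z)=\min\big\{1,\ \rho(x),\ (t-t_0)^{1/2},\ (t_0+T-t)^{1/2}\big\}.
\]
Including the final time in $\delta$ allows us to work with interior estimates only. For $f\colon D\to\cT_{<\gamma_1}$ and $\sigma\in\R$ let
\begin{equation}\label{norm}
\|f\|_{\gamma_1,\sigma}=\sup_{z,\beta}\frac{|f(z)|_\beta}{\delta(z)^{\sigma-\beta}}
+\sup_{z,z',\beta}\frac{|f(z')-\Gamma_{z'z}f(z)|_\beta}{\delta(z)^{\sigma-\gamma_1}\|z-z'\|^{\gamma_1-\beta}},
\end{equation}
where $0<\|z-z'\|\le\delta(z)/2$ in the second supremum. Let $0<\eta\le\alpha$. For $U\colon D\to\cU_{<\gamma+2}$ with $\one$-coefficient $u$, we define $\tn U_\eta$ as the sum of $\|u\|_{C^\eta(\overline D)}$ and the expression \eqref{norm} for $\|U\|_{\gamma+2,\eta}$, in which $\beta=0$ is omitted from the first supremum.

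Both norms define Banach spaces. In both, increments with $\|z-z'\|\ge c\delta(z)$ are controlled by the other terms, so it suffices to check increments with $\|z-z'\|\le c\delta(z)$ for any fixed $c>0$. Restriction to a shorter cylinder does not increase $\tn U_\eta$, since all positive homogeneities in $\cU$ are at least $\eta$.

\begin{lem}\label{lemCalc}
Let $T\le1$.
\begin{itemize}
\item[(i)] If $\sigma\ge\sigma'$, then $\|f\|_{\gamma_1,\sigma'}\le T^{(\sigma-\sigma')/2}\|f\|_{\gamma_1,\sigma}$. If $\gamma_2<\gamma_1$, then $\|\cQ_{<\gamma_2}f\|_{\gamma_2,\sigma}\lesssim\|f\|_{\gamma_1,\sigma}$.
\item[(ii)] $\|U\|_{\gamma+2,0}\lesssim\|u\|_\infty+T^{\eta/2}\tn U_\eta$ and $\|\sD_iU\|_{\gamma+1,\eta-1}\lesssim\tn U_\eta$.
\item[(iii)] In the situation of {\rm(R2)}, with $\gamma_3=\min\{\gamma_1+\alpha_2,\gamma_2+\alpha_1\}$,
\[
\|\cQ_{<\gamma_3}(f_1f_2)\|_{\gamma_3,\sigma_1+\sigma_2}\lesssim\|f_1\|_{\gamma_1,\sigma_1}\|f_2\|_{\gamma_2,\sigma_2},
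\]
and $U\mapsto\hat G(U)$ is bounded and Lipschitz on bounded sets for the norm $\|\cdot\|_{\gamma+2,0}$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from the definitions, because $\delta\le\sqrt T$ and because $\sD_i$ commutes with $\Gamma$, lowers homogeneities by one and annihilates $\one$.

For (iii), fix $z_0\in D$ and put $r=\delta(z_0)/8$ and $\Lambda(t,x)=z_0+(r^2t,rx)$. Let $\Theta$ act on $\cT_\beta$ as multiplication by $r^\beta$, and set
\[
\tilde f=r^{-\sigma}\Theta f\circ\Lambda,\qquad\tilde\Gamma_{zz'}=\Theta\,\Gamma_{\Lambda z,\Lambda z'}\,\Theta^{-1}.
\]
On $B(0,1)$ the maps $\tilde\Gamma$ satisfy the model bounds uniformly in $z_0$. The supremum over $z_0$ of the unweighted $\cD^{\gamma_1}$-norms of $\tilde f$ on $B(0,1)$ is equivalent to $\|f\|_{\gamma_1,\sigma}$. Since $\Theta$ is multiplicative and fixes $\one$, this rescaling commutes with products, and for $\sigma=0$ with $\hat G$. Now apply (R2).
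\end{proof}

\section{Main results}\label{secMain}

Let $0<\eta<\min\{a,\alpha\}$. By a classical solution of \eqref{renA} or \eqref{renB} on $[0,T]$ we mean a solution in $C^\eta([0,T]\times\bdom)$ that is smooth in $(0,T)\times\dom$ and for which $\delta^{1-\eta}\nabla u_\eps$ is bounded. We shall see that classical solutions are unique and exist up to a maximal time $T_\eps>0$.

\begin{thm}\label{thmA}
Let Assumptions~\ref{assO} and \ref{assN} hold in case {\rm(A)}. Let $0<\eta<\min\{a,\alpha\}$ and $u_0\in C^\eta_0(\dom)$. There are a random time $T_*\in(0,\infty]$ and a random function $u$ on $[0,T_*)\times\bdom$, both independent of $\varrho$, with the following properties.

For every $T<T_*$, the function $u$ belongs to $C^\eta([0,T]\times\bdom)$ and vanishes on $[0,T]\times\partial\dom$. If $T_*<\infty$, then $\|u(t)\|_{C^\eta(\bdom)}\to\infty$ as $t\uparrow T_*$. For all $T,\kappa>0$, the classical solutions of \eqref{renA} satisfy
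\[
\lim_{\eps\to0}\wP\Big(T<T_*\ \text{ and }\ \big[\,T_\eps\le T\ \text{ or }\ \|u_\eps-u\|_{C^\eta([0,T]\times\bdom)}>\kappa\,\big]\Big)=0 .
\]
\end{thm}

In case (B), let $\Psi$ be the mild solution of the linear equation $L\Psi=\xi$ on $(0,\infty)\times\dom$ with zero initial and boundary data. Let $\Psi_\eps$ be the corresponding solution for $\xi_\eps$.

\begin{thm}\label{thmB}
Let $\dom\subset\R^3$ satisfy Assumption~\ref{assO}. Let $0<\eta<\min\{a,1/2\}$ and $u_0\in C^\eta_0(\dom)$. The classical solutions of \eqref{renB} exist for all times. There is a random function $v$ on $[0,\infty)\times\bdom$, independent of $\varrho$ and vanishing on $[0,\infty)\times\partial\dom$, such that for every $T>0$
\[
u_\eps-\Psi_\eps\to v\quad\text{in probability in }C^\eta([0,T]\times\bdom).
\]
In particular, $u_\eps\to\Psi+v$ in probability as distributions on $(0,\infty)\times\dom$. Moreover, there is an almost surely finite random variable $C_T$, not depending on $u_0$, such that
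\begin{equation}\label{cdfi}
\sup_{x\in\dom}|v(t,x)|\le C_T\,t^{-1/2},\qquad 0<t\le T.
\end{equation}
\end{thm}

Now let $\dom\subset\R^2$ be a polygon that coincides near the origin with the sector $\{r>0,\ 0<\theta<\pi/\mu\}$, where $\mu\in(1/2,1)$. Other non-convex corners are allowed. Assumption~\ref{assO} holds with some $a>1/2$, which we fix. Put $S(x)=r^\mu\sin(\mu\theta)$.

\begin{thm}\label{thmC}
In the situation of Theorem~\ref{thmA}, let $\dom$ be such a polygon, and let $\alpha>\mu$ and $\eta>1/2$. Almost surely there is a function $\Phi$ on $(0,T_*)$, locally H\"older continuous with exponent $(\alpha-\mu)/2$, such that
\[
|u(t,x)-\Phi(t)S(x)|\le C|x|^\alpha
\]
for all $x\in\dom$ near the origin. The random constant $C$ is locally uniform in $t\in(0,T_*)$.
\end{thm}

\begin{rem}
{\bf(i)} The limits are also characterised without approximation, as the unique solutions in the sense of Definition~\ref{defSol}.

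{\bf(ii)} Assumption~\ref{assO} is necessary for the linear estimate on which the theorems rest; see Remark~\ref{remSharp}. On a non-convex polygon, the function $S$ shows that the H\"older exponent cannot exceed $\mu$, even without noise.

{\bf(iii)} We do not treat Neumann conditions, for which boundary renormalisation occurs already on a cube \cite{GH22}. Nor do we treat distributional initial data.
\end{rem}

\begin{ex}
Let $\xi$ be spatial white noise on $\R^2$ and consider $Lu_\eps=G(u_\eps)(\xi_\eps-c_\eps G'(u_\eps))$, where $c_\eps$ is the usual logarithmically divergent constant. On every bounded simply connected domain, $u_\eps$ converges up to $T_*$ in $C^\eta$ for any $\eta<1/2$ with $u_0\in C^\eta_0(\dom)$. On the L-shaped domain one may take any $\eta<2/3$. If $\eta>1/2$, then at the re-entrant corner
\[
u(t,x)=\Phi(t)\,r^{2/3}\sin(2\theta/3)+O(r^{1-\kappa})
\]
for every $\kappa>0$, and $\Phi$ is locally H\"older continuous with every exponent below $1/6$.
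\end{ex}

\section{Auxiliary results}\label{secAux}

In Subsections~\ref{secHeat} and \ref{secSch} we work on $D=(0,T)\times\dom$ with $T\le1$. The results hold equally for time-shifted cylinders.

\subsection{The heat equation with a distributional right-hand side}\label{secHeat}

\begin{lem}\label{lemOcc}
Let $0<\eta<1$, let $g$ be a Borel function on $D$ with $|g|\le\delta^{\eta-2}$, and put
\[
w(t,x)=\E_x\int_0^{t\wedge\tau}g(t-s,W_s)\,\dl s .
\]
Then $|w(t,x)|\lesssim t^{\eta/2}$. If $\eta<a$, then also $|w(t,x)|\lesssim\rho(x)^\eta$.
\end{lem}

\begin{proof}
By Assumption~\ref{assO} there is $C_1$ such that $\wP_y(\tau>C_1r^2)\le1/2$ whenever $\rho(y)\le2r$. Consider successive visits of $W$ to $\{\rho\le2r\}$ that are at least $C_1r^2$ apart in time. By the strong Markov property, the expected number of such visits before $\tau$ is at most two. Hence, from any starting point, the expected time spent in $\{\rho\le2r\}$ before $\tau$ is at most $2C_1r^2$.

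Once $W$ has reached $\{\rho\ge r\}$, it stays in $\dom$ for a further time $r^2$ with probability at least $c(d)>0$. The probability of reaching this set before $\tau$ is therefore at most $c(d)^{-1}\wP_x(\tau>r^2)\lesssim(\rho(x)/r)^a$. The two observations give
\begin{equation}\label{layer}
\E_x\int_0^\tau 1_{\{r<\rho(W_s)\le2r\}}\,\rho(W_s)^{\eta-2}\,\dl s\lesssim r^\eta\min\{1,(\rho(x)/r)^a\}.
\end{equation}

Since $T-(t-s)\ge s$, we have
\[
|g(t-s,y)|\le\rho(y)^{\eta-2}+(t-s)^{\eta/2-1}+s^{\eta/2-1}.
\]
For the first term, sum \eqref{layer} over dyadic $r\le\sqrt t$, and use $\rho^{\eta-2}\lesssim t^{\eta/2-1}$ on the rest of $\dom$. This gives the bound $t^{\eta/2}$. If $\eta<a$, summing \eqref{layer} over all dyadic $r$ gives the bound $\rho(x)^\eta$. Because $s\mapsto\wP_x(\tau>s)$ is decreasing, the other two terms contribute at most
\[
2\int_0^t\wP_x(\tau>s)\,s^{\eta/2-1}\,\dl s\lesssim\int_0^t\min\big\{1,(\rho(x)/\sqrt s)^a\big\}s^{\eta/2-1}\,\dl s,
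\]
which satisfies the same two bounds.
\end{proof}

We need the classical Schauder estimate in the following form. Let $0<\eta<1$, and let $\zeta$ be a distribution supported in $\overline B(z_0,r)$ with $|\zeta(\varphi_z^\lambda)|\le\lambda^{\eta-2}$ for all $z$ and all $\lambda\le r$. Then
\begin{equation}\label{class}
\|P*\zeta\|_\infty\lesssim r^\eta,\qquad[P*\zeta]_\eta\lesssim1,\qquad|\nabla P*\zeta|\lesssim r^{\eta-1}\ \text{ outside }B(z_0,2r).
\end{equation}
Indeed, scaling reduces this to $r=1$, where it is the usual estimate together with the smoothness and decay of $P$ away from the origin.

For a distribution $\zeta$ on $D$ we define
\[
\|\zeta\|_{\eta-2}=\sup\big\{\lambda^{2-\eta}|\zeta(\varphi_z^\lambda)|:\ z\in D,\ \lambda\le\delta(z)/16,\ \varphi\text{ a test function}\big\}.
\]
No extension of $\zeta$ across the boundary is assumed.

\begin{lem}\label{lemPar}
Let $0<\eta<1$ and $\|\zeta\|_{\eta-2}\le1$. Then $\zeta=Lw_1+g$, where $g$ is smooth and
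\[
|w_1|\lesssim\delta^\eta,\qquad[w_1]_\eta\lesssim1,\qquad|g|\lesssim\delta^{\eta-2}.
\]
\end{lem}

\begin{proof}
Take a Whitney partition of unity $(\chi_j)$ of $D$. Thus $\chi_j$ is supported in $B(z_j,r_j)$ with $r_j=\delta(z_j)/20$, we have $|\partial^k\chi_j|\lesssim r_j^{-|k|}$, and the balls $B(z_j,4r_j)$ have bounded overlap. Let $\tilde\chi_j$ equal one near $\overline B(z_j,2r_j)$, be supported in $B(z_j,3r_j)$ and satisfy the same derivative bounds.

The estimates \eqref{class} apply to $p_j=P*(\chi_j\zeta)$. Put $w_1=\sum_j\tilde\chi_jp_j$. Each summand is $O(r_j^\eta)$ and has bounded $C^\eta$-seminorm, and boundedly many summands are non-zero at any given point. This proves the bounds on $w_1$. Finally,
\[
g=\zeta-Lw_1=\sum_j\big(2\nabla\tilde\chi_j\cdot\nabla p_j-p_jL\tilde\chi_j\big).
\]
The $j$-th term is supported outside $B(z_j,2r_j)$. It is therefore smooth, and it is $O(r_j^{\eta-2})$ by \eqref{class}.
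\end{proof}

\begin{proposition}\label{propHeat}
Let $0<\eta<a$, $\|\zeta\|_{\eta-2}<\infty$ and $u_0\in C^\eta_0(\dom)$. There is a unique $w\in C(\overline D)$ with $Lw=\zeta$ in $D$, $w=0$ on $[0,T]\times\partial\dom$ and $w(0)=u_0$. It satisfies
\[
\|w\|_{C^\eta(\overline D)}\lesssim\|\zeta\|_{\eta-2}+\|u_0\|_{C^\eta(\bdom)}.
\]
\end{proposition}

For $u_0=0$ we write $w=\cP_D\zeta$. Then $\|\cP_D\zeta\|_\infty\lesssim T^{\eta/2}\|\zeta\|_{\eta-2}$.

\begin{proof}
Uniqueness is the weak maximum principle. Since $\|\Delta u_0\|_{\eta-2}\lesssim\|u_0\|_{C^\eta}$, we may subtract $u_0$ and assume $u_0=0$. By Lemma~\ref{lemPar} we may then assume that $\zeta=g$ is smooth with $|g|\le\delta^{\eta-2}$.

Let $w$ be as in Lemma~\ref{lemOcc}. Approximating $g$ by compactly supported functions shows that $w$ is smooth and $Lw=g$ in $D$. Moreover, $|w|\lesssim\delta_0^\eta$, where $\delta_0(t,x)=\min\{\rho(x),\sqrt t\}$.

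It remains to estimate $|w(z)-w(z')|$ for $z=(t,x)$ and $z'=(t',x')$ in $D$ with $t'\le t$. Put $r=\delta_0(z)/2$. If $\|z-z'\|\ge r/2$, the bound $|w|\lesssim\delta_0^\eta$ suffices. Otherwise consider $Q=(t-r^2,t)\times\{y:|y-x|<r\}$. On $Q$ we have $|g(s,y)|\lesssim(t-s)^{\eta/2-1}$. Hence $|(1_Qg)(\varphi_{z''}^\lambda)|\lesssim\lambda^{\eta-2}$ for all $z''$ and $\lambda$, and \eqref{class} applies to $p=P*(1_Qg)$. The function $w-p$ is caloric in $Q$ and is $O(r^\eta)$ there. Interior estimates give
\[
|(w-p)(z)-(w-p)(z')|\lesssim r^{\eta-1}\|z-z'\|\lesssim\|z-z'\|^\eta .
\]
Together with $[p]_\eta\lesssim1$, this completes the proof.
\end{proof}

\begin{rem}\label{remSharp}
Conversely, suppose that the conclusion of Proposition~\ref{propHeat} holds for some $\eta$ on a bounded open set, uniformly in $T\le1$. The constant function $\zeta=T^{\eta/2-1}$ satisfies $\|\zeta\|_{\eta-2}\lesssim1$. Therefore
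\[
T^{\eta/2}\,\wP_x(\tau>T)\le T^{\eta/2-1}\E_x(\tau\wedge T)=\cP_D\zeta(T,x)\lesssim\rho(x)^\eta .
\]
Times larger than one are covered by the Markov property and the boundedness of $\dom$. So Assumption~\ref{assO} holds with $a=\eta$.
\end{rem}

\subsection{A Schauder estimate for modelled distributions}\label{secSch}

\begin{lem}\label{lemLoc}
Let $0<\eta\le\alpha$, and let $f\colon D\to\cV_{<\gamma}$ satisfy $\|f\|_{\gamma,\eta-2}\le1$. Let $z_0\in D$ and $r=\delta(z_0)/16$. There is a $\cV$-valued $f_0\in\cD^\gamma$ on $\R^{1+d}$, supported in $B(z_0,3r)$ and equal to $f$ on $B(z_0,2r)$, such that
\begin{equation}\label{f0}
\|f_0\|_{\cD^\gamma}\lesssim r^{\eta-2-\gamma},\qquad|(\cR f_0)(\varphi_z^\lambda)|\lesssim\lambda^{\eta-2}\quad(z\in\R^{1+d},\ \lambda\le r).
\end{equation}
In particular, $\|\cR f\|_{\eta-2}\lesssim1$.
\end{lem}

\begin{proof}
Let $\chi$ equal one on $B(z_0,2r)$ and be supported in $B(z_0,3r)$, with $|\partial^k\chi|\lesssim r^{-|k|}$. Put $f_0=\cQ_{<\gamma}(\Tay\chi\cdot f)$ and extend it by zero. As $\|\Tay\chi\|_{\gamma+2,0}\lesssim1$, Lemma~\ref{lemCalc} gives $\|f_0\|_{\gamma,\eta-2}\lesssim1$. In particular $|f_0|_\beta\lesssim r^{\eta-2-\beta}$.

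This proves the first bound in \eqref{f0} for increments with $\|z-z'\|\le r$. For the others,
\[
|f_0(z')-\Gamma_{z'z}f_0(z)|_\beta\lesssim\sum_{\beta\le\beta'<\gamma}\|z-z'\|^{\beta'-\beta}r^{\eta-2-\beta'}\lesssim r^{\eta-2-\gamma}\|z-z'\|^{\gamma-\beta}.
\]
By (R1), for $\lambda\le r$,
\[
|(\cR f_0)(\varphi_z^\lambda)|\lesssim r^{\eta-2-\gamma}\lambda^\gamma+\sum_\beta r^{\eta-2-\beta}\lambda^\beta\lesssim\lambda^{\eta-2},
\]
because all homogeneities $\beta$ in $\cV$ are at least $\alpha-2\ge\eta-2$. The last assertion follows since $\cR f=\cR f_0$ on $B(z_0,2r)$.
\end{proof}

We shall use the following consequence of (R1): a $\bar\cT$-valued element $U$ of $\cD^{\gamma+2}$ with $\cR U=0$ vanishes. Indeed, $\Pi_zU(z)$ is a polynomial of degree less than $\gamma+2$ whose pairing with every $\varphi_z^\lambda$ is $O(\lambda^{\gamma+2})$.

\begin{thm}\label{thmS}
Let $0<\eta<a$ and $\eta\le\alpha$. Let $f\colon D\to\cV_{<\gamma}$ satisfy $\|f\|_{\gamma,\eta-2}<\infty$. There is a unique element $U=\cK_Df$ of $\cD^{\gamma+2}$ on $D$ such that $U-\cI f$ is $\bar\cT$-valued and $\cR U=\cP_D\cR f$. It depends linearly on $f$, and
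\[
\tn{\cK_Df}_\eta\lesssim\|f\|_{\gamma,\eta-2}.
\]
\end{thm}

\begin{proof}
Uniqueness, also on open subsets of $D$, follows from the preceding observation, and it implies linearity. Let $\|f\|_{\gamma,\eta-2}=1$ and $w=\cP_D\cR f$. By Lemma~\ref{lemLoc} and Proposition~\ref{propHeat}, $\|w\|_{C^\eta(\overline D)}\lesssim1$.

\emph{Step 1: local construction.} Fix $z_0\in D$, let $r$ and $f_0$ be as in Lemma~\ref{lemLoc}, and put $\zeta_0=\cR f_0$. Write
\[
q:=w-w(z_0)-K*\zeta_0=\big(w-w(z_0)-P*\zeta_0\big)+(P-K)*\zeta_0 .
\]
The first term on the right is caloric in $B(z_0,2r)$, and it is $O(r^\eta)$ there by \eqref{class} and \eqref{f0}. Since $P-K$ is smooth, \eqref{f0} shows that all derivatives of the second term are $O(r^{d+\eta})$ on this ball. Interior estimates therefore give
\begin{equation}\label{q}
|\partial^kq|\lesssim r^{\eta-|k|}\quad\text{on }B(z_0,r),\text{ for every }k.
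\end{equation}
On $B(z_0,r)$ define
\[
U=\cK f_0+\Tay q+w(z_0)\one .
\]
By (R3), $U-\cI f$ is $\bar\cT$-valued and $\cR U=w$. By uniqueness, these local definitions agree on overlaps and define $U$ on $D$.

\emph{Step 2: increments.} Apply (R3) and \eqref{f0} to $\cK f_0$, and Taylor's theorem and \eqref{q} to $\Tay q$. For $z,z'\in B(z_0,r)$ we obtain
\[
|U(z')-\Gamma_{z'z}U(z)|_\beta\lesssim r^{\eta-(\gamma+2)}\|z-z'\|^{\gamma+2-\beta},
\]
which is the required bound. Using (R1) for $\cK f_0$ and Taylor's theorem for $q$, we also get
\begin{equation}\label{rec}
|(w-\Pi_{z_0}U(z_0))(\varphi_{z_0}^r)|\lesssim r^\eta .
\end{equation}

\emph{Step 3: coefficients.} The non-polynomial part of $U(z_0)$ is $\cI f(z_0)$, and
\[
|\cI f(z_0)|_\beta\lesssim|f(z_0)|_{\beta-2}\lesssim r^{\eta-\beta}.
\]
Hence $|(\Pi_{z_0}\cI f(z_0))(\varphi_{z_0}^r)|\lesssim r^\eta$. Write the polynomial part as $w(z_0)\one+\sum_{k\ne0}c_kX^k$. We have $|(w-w(z_0))(\varphi_{z_0}^r)|\lesssim r^\eta$ by the H\"older bound. Together with \eqref{rec} this yields
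\[
\Big|\sum_{0<|k|<\gamma+2}c_k\,r^{|k|}\int z^k\varphi(z)\,\dl z\Big|\lesssim r^\eta
\]
for all test functions $\varphi$. Choosing $\varphi$ with exactly one non-zero moment in this range gives $|c_k|\lesssim r^{\eta-|k|}$. Thus $\tn U_\eta\lesssim1$.
\end{proof}

\subsection{The linear equation with white noise}\label{secGauss}

This subsection concerns case (B). On $D_\infty=(0,\infty)\times\dom$ put $\delta_\infty(t,x)=\min\{1,\rho(x),\sqrt t\}$, and define
\[
h_\eps=K*\xi_\eps-\Psi_\eps,\qquad h=K*\xi-\Psi .
\]

\begin{lem}\label{lemGauss}
The distribution $h$ is almost surely a smooth function on $D_\infty$. For all $T>0$, $\nu>1/2$ and $k$, the supremum of $\delta_\infty^{\nu+|k|}|\partial^kh|$ over $(0,T)\times\dom$ is almost surely finite, and the corresponding supremum for $h_\eps-h$ tends to zero in probability.
\end{lem}

\begin{proof}
Let $P_\dom(z,z')$ be the Dirichlet heat kernel of $\dom$ for $z,z'\in D_\infty$, and let it be zero for $z'\notin D_\infty$. Put $H(z,z')=K(z-z')-P_\dom(z,z')$. Then $h(z)=\xi(H(z,\cdot))$ and $h_\eps(z)=\xi_\eps(H(z,\cdot))$. We claim that
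\[
|H(z,z')|\lesssim(\delta_\infty(z)+\|z-z'\|)^{-3}.
\]
For $\|z-z'\|\ge\delta_\infty(z)/2$ this follows from $0\le P_\dom(z,z')\le P(z-z')\lesssim\|z-z'\|^{-3}$. Otherwise $z'\in D_\infty$, and Hunt's formula gives
\[
P(z-z')-P_\dom(z,z')=\E_xP(t-t'-\tau,W_\tau-x')\lesssim\rho(x')^{-3}\lesssim\delta_\infty(z)^{-3},
\]
while $K-P$ is bounded. This proves the claim.

The singularities of the two kernels cancel. More precisely, $L_zH(z,z')=\omega(z-z')$ in $D_\infty$, where the smooth compactly supported function $\omega$ is $LK$ minus the Dirac mass at zero. Interior estimates therefore give $|\partial_z^kH(z,z')|\lesssim\delta_\infty(z)^{-|k|}(\delta_\infty(z)+\|z-z'\|)^{-3}$. Since the parabolic dimension is five,
\[
\|\partial_z^kH(z,\cdot)\|_{L_2(\R^4)}\lesssim\delta_\infty(z)^{-1/2-|k|}.
\]
Mollification is uniformly bounded on $L_2$ and converges strongly to the identity. Hence the centred Gaussian variable $\partial^k(h_\eps-h)(z)$ has standard deviation $\lesssim\delta_\infty(z)^{-1/2-|k|}$ uniformly in $\eps$, and this standard deviation tends to zero for each $z$. For large $p$, Sobolev's inequality on Whitney balls gives
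\[
\E\sup_{(0,T)\times\dom}\big(\delta_\infty^{\nu+|k|}|\partial^k(h_\eps-h)|\big)^p\lesssim\sum_{|l|\le|k|+2}\int_{(0,T+1)\times\dom}\delta_\infty^{(\nu+|l|)p-5}\,\E|\partial^l(h_\eps-h)|^p\,\dl z .
\]
The integrand is $O(\delta_\infty^{(\nu-1/2)p-5})$, which is bounded for large $p$. So the right-hand side tends to zero by dominated convergence. The same estimate for $h$ proves the first two assertions.
\end{proof}

With the model $Z$ we associate $Y=\cI\Xi-\Tay h$, and with $Z_\eps$ we associate $Y_\eps=\cI\Xi-\Tay h_\eps$. The symbol $\cI\Xi$ has homogeneity $-\nu$ and is invariant under $\Gamma$. So Lemma~\ref{lemGauss} bounds $\|Y\|_{\gamma+2,-\nu}$ uniformly over all cylinders contained in $(0,T)\times\dom$, and $Y_\eps\to Y$ in this norm in probability. The reconstructions of $Y$ and $Y_\eps$ are $\Psi$ and $\Psi_\eps$.

\section{Proof of the main results}\label{secProof}

Fix $0<\eta<\eta_1<\min\{a,\alpha,2\eta\}$. In case (B) we first choose $\nu$ so close to $1/2$ that $\eta<\alpha=2-3\nu$. By the \emph{data} we mean the model, together with $Y$ in case (B). From now on, constants may also depend on a bound for $\|Y\|_{\gamma+2,-\nu}$.

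\subsection{Local solutions and their stability}

This subsection is deterministic and covers both cases.

\begin{definition}\label{defSol}
A solution on a cylinder $D=(t_0,t_0+T)\times\dom$ with initial value $u_0\in C^\eta_0(\dom)$ is a function $U\colon D\to\cU_{<\gamma+2}$ with $\tn U_\eta<\infty$ such that $U-\cI\cN(U)$ is $\bar\cT$-valued and $u=\cR U$ satisfies
\[
Lu=\cR\cN(U)\ \text{ in }D,\qquad u=0\ \text{ on }[t_0,t_0+T]\times\partial\dom,\qquad u(t_0)=u_0 .
\]
\end{definition}

\begin{proposition}\label{propLoc}
\begin{itemize}
\item[(i)] Solutions are unique. For $t_0=0$ there is a maximal $T_*\in(0,\infty]$ such that a solution exists on $(0,T)\times\dom$ for every $T<T_*$. If $T_*<\infty$, then $\|u(t)\|_{C^\eta(\bdom)}\to\infty$ as $t\uparrow T_*$.
\item[(ii)] Suppose that a sequence of data converges on bounded time intervals, and let $T<T_*$, where $T_*$ belongs to the limit. Then the corresponding solutions $u_j$ with initial value $u_0$ exist beyond time $T$ for large $j$, and $u_j\to u$ in $C^\eta([0,T]\times\bdom)$.
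\end{itemize}
\end{proposition}

\begin{proof}
Let $T\le1$. We claim that, for $\tn U_\eta,\tn{U'}_\eta\le R$,
\begin{equation}\label{Nest}
\|\cN(U)\|_{\gamma,\eta_1-2}\le C_R,\qquad\|\cN(U)-\cN(U')\|_{\gamma,\eta_1-2}\le C_R\tn{U-U'}_\eta .
\end{equation}
This follows from Lemma~\ref{lemCalc} by adding up the weights $\sigma$ of the factors. In case (A), smooth functions of $U$ have weight $0$, the derivatives $\sD_iU$ have weight $\eta-1$, and $\Xi_l$ has weight $\alpha-2$. So the terms of $\cN(U)$ have weights $\alpha-2$, $2\eta-2$, $\eta-1$ and $0$, and before truncation their order is at least $\gamma+\alpha$. In case (B), $Y^iU^{3-i}$ has weight $-i\nu\ge\alpha-2$ and order at least $\gamma+2-2\nu$. All these weights exceed $\eta_1-2$ and all these orders exceed $\gamma$, which proves \eqref{Nest}.

(i) Let $w_0$ be the caloric function with initial value $u_0$ given by Proposition~\ref{propHeat}. Interior estimates and the maximum principle give
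\begin{equation}\label{init}
\tn{\Tay w_0}_\eta\lesssim\|u_0\|_{C^\eta},\qquad\|\Tay w_0\|_{\gamma+2,0}\lesssim\|u_0\|_\infty .
\end{equation}
By the uniqueness statements in Proposition~\ref{propHeat} and Theorem~\ref{thmS}, $U$ is a solution if and only if $\tn U_\eta<\infty$ and
\begin{equation}\label{fix}
U=\Tay w_0+\cK_D\cN(U).
\end{equation}
Theorem~\ref{thmS} and Lemma~\ref{lemCalc}(i) give $\tn{\cK_Df}_\eta\lesssim T^{(\eta_1-\eta)/2}\|f\|_{\gamma,\eta_1-2}$. By \eqref{Nest}, the right-hand side of \eqref{fix} is thus a contraction on the ball of any radius $R\ge\tn{\Tay w_0}_\eta+1$, provided that $T$ is small in terms of $R$ and the data.

This gives existence for a time that depends only on $\|u_0\|_{C^\eta}$ and the data. Restriction to shorter cylinders does not increase $\tn\cdot_\eta$, so applying the contraction estimate on successive short cylinders gives uniqueness. Two solutions on overlapping cylinders that agree on the overlap define a solution on the union. Indeed, at each point the weight $\delta$ of the union is comparable to that of one of the two cylinders. Restarting shortly before the end of the current interval now yields the maximal solution and the blow-up criterion.

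(ii) Choose $T'\in(T,T_*)$ and put $M=\|u\|_{C^\eta([0,T']\times\bdom)}+1$. Let $T_0$ be the existence time from (i) for initial values of norm at most $M$, which can be chosen uniformly in $j$. Cover $[0,T']$ by finitely many overlapping intervals of length at most $T_0$. By induction it suffices to treat one cylinder $D$ of this length, assuming that the initial values converge in $C^\eta(\bdom)$.

On $D$ the norms $\tn{U_j}_\eta$ are bounded. The coefficients of $U_j$ are therefore locally bounded and locally equicontinuous. Along a subsequence they converge locally uniformly to those of some $U$, which satisfies $\tn U_\eta<\infty$ for the limiting model. By \eqref{Nest}, Lemma~\ref{lemLoc} and Proposition~\ref{propHeat} with exponent $\eta_1$, the functions $u_j-w_{0,j}$ are bounded in $C^{\eta_1}(\overline D)$. So they converge in $C^\eta(\overline D)$. The caloric parts $w_{0,j}$ converge in $C^\eta(\overline D)$ by Proposition~\ref{propHeat}. Hence $u_j\to\cR U$ in $C^\eta(\overline D)$.

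The lifted nonlinearities $\cN_j(U_j)$ converge to $\cN(U)$ at every point, so $U-\cI\cN(U)$ is $\bar\cT$-valued. The bound (R1) for $Lu_j=\cR_j\cN_j(U_j)$ is locally uniform in $j$ and passes to the limit. By the uniqueness in (R1), $L\cR U=\cR\cN(U)$. Thus $U$ is the solution for the limiting data. Since this solution is unique, the whole sequence converges.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{secIdent}

We first identify the solutions for the models $Z_\eps$, in both cases. Let $U$ be such a solution. Since $Z_\eps$ is smooth, (R1) and \eqref{Nest} show that $\cR\cN(U)$ is a continuous function bounded by a multiple of $\delta^{\eta-2}$. The interior gradient estimate then gives $|\nabla\cR U|\lesssim\delta^{\eta-1}$. By (R4), the function $\cR U$ solves \eqref{renA} in case (A), and $\Psi_\eps+\cR U$ solves \eqref{renB} in case (B). Interior regularity shows that these are classical solutions.

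Classical solutions are unique. Indeed, let $w$ be the difference of two of them with the same initial value on a cylinder of length $T\le1$, and put $N(w)=\|w\|_\infty+\sup\delta^{1-\eta}|\nabla w|$. The nonlinearity is at most quadratic in the gradient, so $|Lw|\le C\delta^{2\eta-2}N(w)$. Proposition~\ref{propHeat} and the interior gradient estimate give $N(w)\le CT^{\eta/2}N(w)$. Thus $w=0$ for small $T$, and this can be iterated. In particular, $T_\eps$ is at least the maximal time of Proposition~\ref{propLoc} for $Z_\eps$.

In case (A), let $u$ and $T_*$ be given by Proposition~\ref{propLoc}(i) for the limiting model $Z$. They are measurable by Proposition~\ref{propLoc}(ii), and they do not depend on $\varrho$. Every sequence $\eps_j\to0$ has a subsequence along which $Z_{\eps_j}\to Z$ almost surely on all compact sets. Proposition~\ref{propLoc}(ii) applies along this subsequence, which proves the convergence in probability.\qed

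\subsection{Proof of Theorem~\ref{thmB}}

Fix the data and a bounded time interval, and write $v=\cR U$ for the maximal solution of Proposition~\ref{propLoc}. We show that $T_*=\infty$ and that \eqref{cdfi} holds, with a constant depending only on the time interval and a bound for the data. This applies to both $(Z,Y)$ and $(Z_\eps,Y_\eps)$. The theorem then follows from Subsection~\ref{secIdent}, Lemma~\ref{lemGauss} and Proposition~\ref{propLoc}(ii) by the same subsequence argument.

\emph{Step 1: the existence time depends only on the supremum norm.} Suppose that $\|v(t_0)\|_\infty\le M$ with $M\ge1$, and let $D$ start at $t_0$ and have length $T=cM^{-2}$, where $c\le1$. Theorem~\ref{thmS} and Lemma~\ref{lemCalc} give
\begin{equation}\label{gain}
\|\cK_Df\|_{\gamma+2,0}\lesssim T^{\eta/2}\|f\|_{\gamma,\eta-2}\le T^{1+\sigma/2}\|f\|_{\gamma,\sigma},\qquad\sigma\ge\eta-2 .
\end{equation}
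By \eqref{init}, $\|\Tay w_0\|_{\gamma+2,0}\le C_1M$. On the ball $\|U\|_{\gamma+2,0}\le2C_1M$, estimate \eqref{gain} with $\sigma=-i\nu$ yields
\begin{equation}\label{terms}
\|\cK_D\cQ_{<\gamma}(Y^iU^{3-i})\|_{\gamma+2,0}\lesssim T^{1-i\nu/2}M^{3-i}=c^{1-i\nu/2}M^{1-i(1-\nu)},\qquad i=0,1,2,3.
\end{equation}
The Lipschitz constants of these maps on the ball satisfy the same bounds divided by $M$. Since $\nu<2/3$, we can fix $c$, independently of $M$, so that \eqref{fix} is a contraction on this ball. By \eqref{init} and Theorem~\ref{thmS}, the fixed point satisfies $\tn U_\eta<\infty$. It is thus a solution, and by uniqueness it is the restriction or continuation of the maximal one.

\emph{Step 2: decay.} Put $e=-\cR\cK_D\cQ_{<\gamma}(Y^3+3Y^2U+3YU^2)$. By \eqref{terms}, $\|e\|_\infty\lesssim M^\nu$. Since $U^3$ is function-like, its reconstruction is $v^3$. So $y=v-e$ solves $Ly=-v^3$, vanishes on $\partial\dom$, and satisfies $y(t_0)=v(t_0)$.

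Let $m(t)=(M^{-2}+2(t-t_0))^{-1/2}$, so that $m'=-m^3$. On the open set where $y>m+\|e\|_\infty$ we have $v>m$, and therefore $L(y-m)<0$. By the maximum principle this set is empty. The same argument applies to $-y$. Hence
\[
\|v(t)\|_\infty\le m(t)+CM^\nu,\qquad t_0\le t\le t_0+cM^{-2}.
\]
At the final time, $m=(1+2c)^{-1/2}M$. As $\nu<1$, there are $M_*\ge1$ and $\ell\in(0,1)$ such that, for $M\ge M_*$, we have $\|v\|_\infty\le2M$ on $D$ and $\|v(t_0+cM^{-2})\|_\infty\le\ell M$.

\emph{Step 3: iteration.} Starting from $t_0=0$ and $M_0=\max\{\|u_0\|_\infty,M_*\}$, define
\[
M_{j+1}=\max\{\ell M_j,M_*\},\qquad t_{j+1}=t_j+cM_j^{-2}.
\]
By Step 2, $\|v(t)\|_\infty\le2M_j$ for $t\in[t_j,t_{j+1}]$ with $t<T_*$. So $v$ stays bounded, and Step 1 shows that $T_*$ does not lie in the given time interval. As the interval was arbitrary, $T_*=\infty$. If $M_j>M_*$, then summing a geometric series gives $t_{j+1}\le c(1-\ell^2)^{-1}M_j^{-2}$. Hence $\|v(t)\|_\infty\lesssim\max\{M_*,t^{-1/2}\}$, with a constant independent of $u_0$. This proves \eqref{cdfi}.\qed

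\subsection{Proof of Theorem~\ref{thmC}}

Let $\Sigma_r$ be the sector $\{0<\theta<\pi/\mu\}$ intersected with $\{|x|<r\}$.

\begin{lem}\label{lemSector}
Let $q$ be caloric in $(-1,0)\times\Sigma_1$ and continuous on its closure. Suppose that $q$ vanishes on the two straight sides and that $|q|\le1$. Then there is $b\in\R$ such that $|q-bS|\lesssim s$ on $(-s^2,0)\times\Sigma_s$ for all $s\le1/2$.
\end{lem}

\begin{proof}
The boundary condition does not depend on time. So Caccioppoli's inequality and local boundedness, applied to difference quotients in $t$, bound $\partial_tq$ and $\partial_t^2q$ on $(-1/2,0)\times\Sigma_{3/4}$.

Fix $t$ and transport $q(t,\cdot)$ to a half-disc by the conformal map $(r,\theta)\mapsto(r^\mu,\mu\theta)$. Since $\mu<1$, the resulting function has bounded Laplacian, and it vanishes on the diameter. By odd reflection it is bounded in $C^{1,\beta}$ near the origin for every $\beta<1$. Therefore
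\[
|q(t,x)-b(t)S(x)|\lesssim|x|^{\mu(1+\beta)},\qquad|b(t)|\lesssim1 .
\]
As $\mu>1/2$, we may choose $\beta$ with $\mu(1+\beta)\ge1$. The same argument applied to $q(t,\cdot)-q(t',\cdot)$ gives $|b(t)-b(t')|\lesssim|t-t'|$. Take $b=\lim_{t\uparrow0}b(t)$.
\end{proof}

Let $D$ be a cylinder of length at most one on which the solution $U$ exists, and let $t_*$ range over a compact subset of its time interval. Since $2\eta>1>\alpha$, the weights listed after \eqref{Nest} show that $\|\cN(U)\|_{\gamma,\alpha-2}<\infty$. Lemmas~\ref{lemLoc} and \ref{lemPar}, applied with exponent $\alpha$, do not require $\alpha<a$. They give
\[
u=w_1+w,\qquad|w_1|\lesssim\delta^\alpha\le|x|^\alpha,\qquad Lw=g,\qquad|g|\lesssim\delta^{\alpha-2}.
\]
The function $w$ is continuous and vanishes on $\partial\dom$. For small $r$ put
\[
Q_r=(t_*-r^2,t_*)\times\Sigma_r,\qquad E(r)=\min_{b\in\R}\,\sup_{Q_r}|w-bS|,
\]
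and let $b_r$ be a minimiser.

Let $w'$ solve $Lw'=g$ on $(t_*-r^2,t_*)\times\dom$ with zero initial and boundary data. It exists by Proposition~\ref{propHeat} with exponent $\eta$. The first bound of Lemma~\ref{lemOcc}, with exponent $\alpha$, gives $|w'|\lesssim r^\alpha$. After rescaling, Lemma~\ref{lemSector} applies to $w-w'-b_rS$ on $Q_r$ and yields
\[
E(sr)\le C_1sE(r)+C_2r^\alpha,\qquad s\le1/2 .
\]
Since $\alpha<1$, we can fix $s$ with $C_1s\le s^\alpha/2$. Iteration and the monotonicity of $E$ give $E(r)\lesssim r^\alpha$.

It follows that $|b_r-b_{r/2}|\lesssim r^{\alpha-\mu}$. So $b_r$ converges along dyadic scales to a limit $\Phi(t_*)$, and
\[
\sup_{Q_r}|w-\Phi(t_*)S|\lesssim r^\alpha .
\]
Letting $t\uparrow t_*$ and taking $r=2|x|$ proves the asserted expansion. Finally, for $t<t_*$ close to $t_*$, put $r=2(t_*-t)^{1/2}$. Comparing the expansions for $t$ and $t_*$ at the point with time $t$, radius $r/2$ and angle $\pi/(2\mu)$ gives $|\Phi(t)-\Phi(t_*)|\,r^\mu\lesssim r^\alpha$. This is the asserted H\"older continuity.\qed

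\appendix
\section{Domains satisfying Assumption~\ref{assO}}\label{app}

Let $\dom$ be bounded and open. Suppose that, for some $b\in(0,1]$, all $x\in\dom$ with nearest boundary point $y$, and all $R>\rho(x)$,
\begin{equation}\label{harm}
\wP_x\big(W\text{ leaves }\{|\cdot-y|<R\}\text{ before }\tau\big)\lesssim(\rho(x)/R)^b .
\end{equation}
Since $\dom$ is bounded, it suffices to check this for small $R$. Then
\[
\wP_x(\tau>t)\lesssim(\rho(x)/R)^b+e^{-ct/R^2}.
\]
If $s=\rho(x)/\sqrt t<1$, choose $R=s^\kappa\sqrt t$ with small $\kappa>0$. The right-hand side is then $O(s^{(1-\kappa)b})$. So Assumption~\ref{assO} holds for every $a<b$. Condition \eqref{harm} is known in the following cases.

\begin{itemize}
\item[(i)] Suppose that $\R^d\setminus\dom$ occupies a fixed fraction of the volume of every ball centred on $\partial\dom$. Then $W$ is killed with probability bounded below while crossing each dyadic annulus around $y$, so \eqref{harm} holds for some $b>0$. This covers all Lipschitz domains. The same is true under the weaker capacity density condition \cite{Anc86}.
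\item[(ii)] For simply connected planar domains, Beurling's projection theorem gives $b=1/2$.
\item[(iii)] If $\dom$ is a polygon with largest interior angle $\vartheta>\pi$, then every boundary point is the vertex of an exterior sector of opening $2\pi-\vartheta$ and fixed radius. Comparison with the harmonic measure of a sector of opening $\vartheta$ gives $b=\pi/\vartheta$.
\end{itemize}

\end{document}
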